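\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question}{Question}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\G}{\mathbf{G}}
\newcommand{\Gt}{\widetilde{\mathbf{G}}}
\newcommand{\Qb}{\overline{\mathbf{Q}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\lf}{\mathfrak{l}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Gal}{Gal}
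\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\LS}{L}

\begin{document}

\title{Congruence manifolds of higher rank \\ that are determined by their spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Let $X$ be an irreducible symmetric space of noncompact type and rank at least two. We construct an infinite tower of closed manifolds covered by $X$, each determined up to isometry by its Laplace spectrum among all closed manifolds covered by $X$. Unless $X$ has type $A_n$, $D_{2n+1}$ or $E_6$, every commensurability class of closed quotients of $X$ contains such a tower. We also prove a converse to Vign\'eras for principal congruence manifolds of higher rank. It shows, for instance, that Siegel modular varieties of genus at least three, whose level has only large prime factors, are determined by their volume and their set of geodesic lengths. The method is that of Katz and McReynolds in dimensions two and three. To carry it out we characterize $p$--adic congruence subgroups by eigenvalues and volume, and we recover eigenvalues from lengths by counting. The results do not depend on Schanuel's conjecture.
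\end{abstract}

\section{Introduction}

Closed Riemannian manifolds are called \textbf{isospectral} when their Laplacians on functions have the same eigenvalues, counted with multiplicity. Let $X$ be a symmetric space of noncompact type. We call a closed manifold $M$ with universal cover $X$ \textbf{solitary} if every closed manifold with universal cover $X$ that is isospectral to $M$ is isometric to $M$.

Gelfand \cite{Gel} asked whether a cocompact lattice is determined by the spectrum of its quotient. Vign\'eras \cite{Vig} and Sunada \cite{Sun} showed that in general it is not. In higher rank there are isospectral families for every irreducible $X$ \cite{Spa,McR}, these families can be very large \cite{BL}, and their members need not be commensurable \cite{LSV}. In the positive direction, almost every hyperbolic surface is solitary \cite{Wol}, but rigidity of lattices leaves no room for such a genericity argument in higher rank. There, Prasad and Rapinchuk \cite{PR} recover the commensurability class for most types, assuming Schanuel's conjecture. Bhagwat, Pisolkar and Rajan \cite{BPR} do so unconditionally from the whole representation $L^2(\Gamma\backslash G)$. Neither result identifies a manifold within its class. The following part of Gelfand's problem has, as far as we know, remained open for every $X$ of higher rank.

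\begin{question}
Does $X$ have infinitely many solitary quotients? Does every commensurability class of closed quotients contain one?
\end{question}

Katz and McReynolds \cite{KM} recently found infinite families of spectrally rigid congruence surfaces, and proved an analogue for $3$--manifolds using complex lengths. Their idea is that lengths impose congruences on traces, that these congruences place the unknown group inside a congruence subgroup at each prime, and that the volume then forces equality. We use this idea to answer the first question for all irreducible $X$ of higher rank, and the second outside three types.

From now on $X$ is irreducible of rank $r\geq2$. Let $\g$ be the Lie algebra of $\Isom(X)$, and let $G$ be the adjoint real algebraic group with Lie algebra $\g$. The \textbf{type} of $X$ is the Cartan type of the simple factors of $\g\otimes\mathbf{C}$. A $\Q$--simple adjoint $\Q$--group $\G$ is \textbf{admissible} if $\G_\R$ is the product of $G$ and a compact group. Let $\pi\colon\Gt\to\G$ be the simply connected cover. Given a finite set $S$ of primes and an integer $N\geq1$, a \textbf{level of type} $(S,N)$ is a compact open subgroup $K=\prod K_p$ of $\Gt(\Af)$ in which $K_p$ is
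\begin{itemize}
\item a maximal pro--$p$ subgroup of $\Gt(\Q_p)$, if $p\in S$;
\item the principal congruence subgroup of level $p^n$ of a hyperspecial subgroup, if $p^n$ exactly divides $N$ and $n\geq1$;
\item a compact subgroup of largest Haar measure, for all other $p$.
\end{itemize}
Let $\Gamma_K$ be the image of $\Gt(\Q)\cap K$ in $G(\R)$, and put $X_K=\Gamma_K\backslash X$. Theorem \ref{thm:local} provides a constant $p_0$ depending only on the type of $X$. Our hypotheses are:
\begin{enumerate}
\item[(H1)] $\G$ is admissible, and for every prime $p$ the semisimple anisotropic kernel of $\G$ over $\Q_p$ has no factors of type other than $A_1$.
\item[(H2)] Every prime $p\mid N$ lies outside $S$ and exceeds $p_0$, and $\G$ splits over $\Q_p$.
\item[(H3)] Either $N>1$, or $S$ contains two primes exceeding $p_0$.
\end{enumerate}
By the tables in \cite{T66}, every admissible group satisfies (H1) unless the type is $A_n$ $(n\geq2)$, $D_{2n+1}$ or $E_6$. Hypothesis (H3) makes $\Gt(\Q)\cap K$ torsion free, so that $X_K$ is a manifold. It is closed when $\G$ is anisotropic.

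\begin{theorem}\label{thm:A}
Let $\G$ be anisotropic and satisfy \textup{(H1)}. There is a finite set $S_0$ of primes such that $X_K$ is solitary for every level $K$ of type $(S,N)$, whenever $S\supseteq S_0$ and \textup{(H2)} holds.
\end{theorem}

Levels of type $(\emptyset,N)$ give the principal congruence manifolds. Let $t(\G)$ be the number of $\G(\Q)$--conjugacy classes of levels of type $(\emptyset,1)$. It is finite, and it plays the role of the type number of a quaternion algebra. Write $\LS(M)$ for the set of lengths of closed geodesics of $M$, without multiplicities.

\begin{theorem}\label{thm:B}
Assume \textup{(H1)--(H3)} with $S=\emptyset$, and that $X$ is not of type $B_n$ $(n\geq2)$. Let $K$ be a level of type $(\emptyset,N)$, and let $M=\Lambda\backslash X$ be a manifold with $\Lambda\leq G(\R)$. If $\vol(M)=\vol(X_K)$ and $\LS(M)=\LS(X_K)$, then $M$ is isometric to $X_{K'}$ for some level $K'$ of type $(\emptyset,N)$. In particular there are at most $t(\G)$ such manifolds.
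\end{theorem}

The two equalities hold when $M$ and $X_K$ are closed and isospectral. The condition $\Lambda\leq G(\R)$ is automatic when $\g$ is absolutely simple of type $C_n$, $G_2$, $F_4$, $E_7$ or $E_8$. We deduce the following in \S\ref{sec:app}.

\begin{corollary}\label{cor:C}
Every irreducible symmetric space $X$ of noncompact type and rank at least two covers a tower of solitary closed manifolds whose injectivity radii tend to infinity. If the type of $X$ is not $A_n$, $D_{2n+1}$ or $E_6$, every commensurability class of closed manifolds covered by $X$ contains such a tower.
\end{corollary}

\begin{corollary}\label{cor:D}
Let $g\geq3$, and let $N>1$ have all its prime factors larger than $p_0$. Among manifolds covered by the Siegel upper half space of genus $g$, the Siegel modular variety of full level $N$ is determined up to isometry by its volume and its set of lengths.
\end{corollary}

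Three steps of \cite{KM} fail in higher rank. First, a length is no longer the logarithm of an eigenvalue. Its square is a quadratic form in several logarithms, which is why \cite{PR} needs Schanuel's conjecture. But congruences are closed conditions, so we need the eigenvalues of only one element in each coset of each finite index subgroup. We obtain these by the counting strategy of Pila and Zannier \cite{PZ}, combined with the generic elements of Prasad and Rapinchuk (\S\ref{sec:lengths}). Second, congruences on eigenvalues do not force a group into a principal congruence subgroup (Example \ref{ex}). We show that they bound its volume, and we identify the case of equality (\S\ref{sec:local}). This is a $p$--adic counterpart of the theorems of Gerstenhaber \cite{Ger} and Draisma--Kraft--Kuttler \cite{DKK} on spaces of nilpotent matrices. Third, lengths leave a finite ambiguity, coming from outer automorphisms and from a sign in type $B_n$. We remove it using one singularity of the wave trace. Doyle and Rossetti \cite{DR} use a similar irrationality of weights for nonorientable surfaces.

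\section{Arithmetic groups and levels}\label{sec:arith}

We collect standard facts from \cite{Mar,PlR,T79}.

\subsection{Lattices and lengths}

Give $X$ the metric defined by the Killing form. Then $\Isom(X)=\operatorname{Aut}(\g)$, and $G(\R)$ is a normal subgroup of finite index. We denote this index by $m$, and put $\Lambda^0=\Lambda\cap G(\R)$ for $\Lambda\leq\Isom(X)$. If $\G$ is admissible, then $\G(\Q)$ embeds in $G(\R)$. By Margulis' arithmeticity theorem and \cite[Proposition 1.2]{BP}, for every lattice $\Lambda$ there is an admissible $\G$ such that $\Lambda^0$ is an arithmetic subgroup of $\G(\Q)$.

An isometry $\delta$ that translates a geodesic has a translation length $\ell(\delta)$, and $\delta^m$ is a semisimple element of $G(\R)$. Whenever we write $\ell(\delta)>0$, we mean that $\delta$ is of this kind. Let $\LS(\Lambda)$ be the set of these lengths for $\delta\in\Lambda$.

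Let $g\in G(\R)$ be semisimple. Its hyperbolic part is conjugate to $\exp Y$ with $Y$ in the closed positive Weyl chamber. Put $x(g)=(e^{\alpha_1(Y)},\dots,e^{\alpha_r(Y)})$, where the $\alpha_i$ are the simple restricted roots. Then
\begin{equation}\label{eq:q}
\ell(g)^2=q(\log x(g))
\end{equation}
for a positive definite quadratic form $q$ with rational coefficients, depending only on $X$. We call $g$ \textbf{$\R$--regular} if all $x_i(g)>1$.

Suppose that $g$ lies in an arithmetic subgroup of $\G(\Q)$ and in a maximal $\Q$--torus $T$, with character group $X(T)$ and roots $\Phi$. Then $\ell(g)^2=\sum_{\alpha\in\Phi}(\log|\alpha(g)|)^2$. Each $x_i(g)^2$ equals $\alpha(g)\overline{\alpha(g)}$ for some root $\alpha$. The numbers $\alpha(g)$ are algebraic integers, and the Galois group permutes them. Hence
\begin{equation}\label{eq:height}
x_i(g)\text{ has degree at most }2(\dim\G)^2\text{ and Weil height at most }e^{\ell(g)}.
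\end{equation}

\subsection{Levels}

Fix a Haar measure $\mu$ on $\Gt(\Af)$ and on its factors. Strong approximation says that $\Gt(\Af)=\Gt(\Q)U$ for every compact open subgroup $U$. Therefore there is a constant $c$ such that
\begin{equation}\label{eq:vol}
\vol(\pi(\Lambda_1)\backslash X)=c\,[\Gt(\Q)\cap U:\Lambda_1]/\mu(U)
\end{equation}
for every finite index subgroup $\Lambda_1$ of $\Gt(\Q)\cap U$ on which $\pi$ is injective.

An element $g$ of a $p$--adic group is \textbf{topologically unipotent} if $g^{p^j}\to1$. This is a closed condition, since it is a congruence on the characteristic polynomial in a faithful representation. A compact group of such elements is pro--$p$. The maximal pro--$p$ subgroups of $\Gt(\Q_p)$ are open and conjugate, and every pro--$p$ subgroup lies in one of them \cite[\S3.3]{PlR}.

If $\G$ is unramified at $p$, the compact subgroups of $\Gt(\Q_p)$ of largest measure are the hyperspecial ones, and they are conjugate under $\G(\Q_p)$ \cite[2.5, 3.8.2]{T79}. For every $p$ there are finitely many conjugacy classes of maximal compact subgroups. Together with the finiteness of class numbers, this gives $t(\G)<\infty$. Let $W$ denote the absolute Weyl group of $\G$.

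\begin{lemma}\label{lem:gap}
Let $\G$ be unramified at $p$. A compact subgroup of $\Gt(\Q_p)$ that lies in no hyperspecial subgroup has measure at most $|W|/p$ times that of a hyperspecial subgroup.
\end{lemma}

\begin{proof}
It lies in a parahoric subgroup $P$. The index of an Iwahori subgroup in $P$ is the number of $\mathbf{F}_p$--points of the flag variety of the reductive quotient of $P$. If this variety has dimension $\nu$, the number lies between $p^\nu$ and $|W|p^\nu$. The largest value of $\nu$ occurs exactly for hyperspecial $P$.
\end{proof}

\begin{lemma}\label{lem:class}
There is a finite set $S_1$, containing the primes at which $\G$ ramifies, with the following property. If $S\supseteq S_1$ and \textup{(H2)} holds, all levels of type $(S,N)$ are conjugate under $\G(\Q)$.
\end{lemma}

\begin{proof}
Fix an integral model of $\G$. As the class number is finite, we can choose $S_1$ so that the model is reductive outside $S_1$ and
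\[
\G(\Af)=\G(\Q)\cdot\Big(\prod_{p\in S_1}\G(\Q_p)\times\prod_{p\notin S_1}\G(\Z_p)\Big).
\]
Let $K^0$ be a level of type $(S,N)$ whose components outside $S$ come from this model, so that $\G(\Z_p)$ normalizes $K^0_p$. Any level $K$ of the same type is conjugate to $K^0$ under $\G(\Af)$. After conjugating by $\G(\Q)$ we may therefore assume $K_p=K_p^0$ for $p\notin S$. The components at $p\in S$ are conjugate under $\Gt(\Q_p)$. So $K=hK^0h^{-1}$ with $h\in\Gt(\Af)=\Gt(\Q)K^0$.
\end{proof}

\subsection{Generic elements}

We shall compare two admissible groups $\G_1,\G_2$, each of dimension at most $d_0$. Fix a Galois number field $F$ that splits both and contains all roots of unity of degree at most $d_0^2$. Let $\G$ be either group. An element $\gamma\in\G(\Q)$ is \textbf{generic} if it is $\R$--regular and regular semisimple, and $\Gal(\Qb/F)$ acts on the characters of its maximal torus $T$ through the whole of $W$. In that case $T$ contains a maximal $\R$--split torus.

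For semisimple $g\in\G(\Q)$, let $E(g)\subseteq\Qb^\times\otimes\Q$ be the span of the eigenvalues of $\Ad g$. It is the image of the Galois equivariant evaluation map $X(T)\otimes\Q\to\Qb^\times\otimes\Q$, for any maximal $\Q$--torus $T$ containing $g$.

If $\gamma$ is generic, then $X(T)\otimes\R$ is an irreducible $\Gal(\Qb/\Q)$--module. Indeed, its $W$--constituents are pairwise nonisomorphic and are permuted transitively. Since $\gamma$ has infinite order, evaluation at $\gamma$ is then injective. So $E(\gamma)$ is irreducible of dimension $\rank\G$, and every nontrivial power of $\gamma$ generates a Zariski dense subgroup of $T$.

By a \textbf{coset} in an arithmetic group we always mean a coset of a subgroup of finite index. The next lemma follows the method of \cite[\S3]{PR}.

\begin{lemma}\label{lem:generic}
Let $\Gamma\leq\G(\Q)$ be arithmetic.
\begin{enumerate}
\item For every finite set $V$ of primes, there is a coset in $\Gamma$ consisting of regular semisimple elements whose tori contain a maximal $\Q_p$--split torus for each $p\in V$.
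\item Every coset in $\Gamma$ contains a coset whose $\R$--regular elements are all generic.
\end{enumerate}
\end{lemma}

\begin{proof}
For a maximal $\Q_p$--torus $T_p$, let $\Omega(T_p)$ be the set of regular elements of $\G(\Q_p)$ that are conjugate into $T_p(\Q_p)$. It is open and meets every open subgroup. By strong approximation, a finite index subgroup $\Delta\leq\Gamma$ has open closure in $\prod_{p\in V}\G(\Q_p)$. So $\Delta$ meets $\prod_{p\in V}\Omega(T_p)$, and the intersection contains a coset. This gives (1).

Now let $\gamma_0\Delta$ be a coset. For each conjugacy class of $W$ choose a large prime $p$ that splits completely in $F$ and in the field of definition of a preimage of $\gamma_0$ in $\Gt$. Take these primes distinct, and let $V$ be the set of them. Choose an unramified torus $T_p$ on which Frobenius acts by the given class.

The closure of $\Delta$ contains $\prod_{p\in V}\pi(\Gt(\Z_p))$, which contains $\gamma_0$. So $\gamma_0\Delta$ has the same closure as $\Delta$, and it contains a coset inside $\prod\Omega(T_p)$. For an element of that coset, the image of $\Gal(\Qb/F)$ in $W$ meets every conjugacy class. By Jordan's lemma it is all of $W$.
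\end{proof}

\begin{lemma}\label{lem:many}
Let $C$ be a coset in an arithmetic group $\Gamma\leq\G(\Q)$. There are $c>0$ and arbitrarily large $R$ such that $\tr\Ad$ takes at least $e^{cR}$ values on the $\R$--regular elements of $C$ of length at most $R$.
\end{lemma}

\begin{proof}
We may assume that $C$ is a coset of a normal subgroup $\Delta$, of index $j$. Both $C$ and $\Delta$ are Zariski dense. Let $\nu$ be the dimension of the unipotent radical of a minimal $\R$--parabolic subgroup. A semisimple element is $\R$--regular exactly when it is proximal on $\bigwedge^\nu\operatorname{Lie}(\G)_\R$, that is, when it has an attracting fixed point in the projective space of this representation. By \cite{Pra}, $\Delta$ contains an $\R$--regular element $g$. Let $\xi$ be its attracting point and $\mathcal H$ its repelling hyperplane.

The span $\mathcal A$ of $\Ad\G(\R)$ is a semisimple algebra, so its trace form is nondegenerate. The group $\G$ does not fix $\xi$, because it has no nontrivial characters. By Zariski density we can choose $h_1,\dots,h_s\in C$ such that $h_i\xi\notin\mathcal H$, $h_1\xi\neq h_2\xi$, and the $\Ad h_i$ span $\mathcal A$. Choose small closed balls $B_i$ about $h_i\xi$, disjoint from $\mathcal H$, with $B_1\cap B_2=\emptyset$.

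For large $l$, the element $a_i=h_ig^l\in C$ maps every one of the balls into the interior of $B_i$ and contracts it. Hence every positive word in the $a_i$ is proximal, and $a_1,a_2$ generate a free semigroup.

Let $n$ be a multiple of $j$, and let $w$ run over the $2^n$ positive words of length $n$ in $a_1,a_2$. The elements $wa_i$ lie in $C$ and have length $O(n)$. After applying Lemma \ref{lem:generic} to shrink $C$ at the outset, they are semisimple, and so $\R$--regular. The $\Ad a_i$ span $\mathcal A$, so the $s$ numbers $\tr\Ad(wa_i)$ determine $w$. Thus at least $2^{n/s}$ traces occur.
\end{proof}

\section{A local conjugation theorem}\label{sec:local}

In this section $\h$ is a split simple Lie algebra over $\Q$, of dimension $d$, with Chevalley lattice $\h_\Z$. Let $\mathcal G$ be a product of copies of the simply connected Chevalley group of $\h$. Write $\mathcal G(p^n)$ for the kernel of $\mathcal G(\Z_p)\to\mathcal G(\Z/p^n)$, and $\mathcal O$ for the ring of integers of $\Qb_p$.

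\begin{definition}
A subgroup $H\leq\mathcal G(\Q_p)$ satisfies the \textbf{eigenvalue condition} $(\mathrm E_n)$ if all eigenvalues of $\Ad h$ lie in $1+p^n\mathcal O$ for every $h\in H$.
\end{definition}

\begin{theorem}\label{thm:local}
There is $p_0>d$, depending only on $\h$, with the following property. Let $p>p_0$ and $n\geq1$, and let $H\leq\mathcal G(\Q_p)$ be an open pro--$p$ subgroup satisfying $(\mathrm E_n)$. Then $\mu(H)\leq\mu(\mathcal G(p^n))$. If equality holds, $H$ is conjugate to $\mathcal G(p^n)$ under the adjoint group $\mathcal G^{\mathrm{ad}}(\Q_p)$.
\end{theorem}

For $\mathrm{SL}_2$, the local theorem of \cite{KM} gives containment in a conjugate with no hypothesis on the measure. That fails already for $\mathrm{SL}_3$.

\begin{example}\label{ex}
Put $A=e_{12}+e_{23}$ and $B=e_{21}-e_{32}$. Every linear combination of $A$ and $B$ is nilpotent. Hence every element of the lattice
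\[
\lf=p^{-1}(\Z_pA+\Z_pB)+p^2\mathfrak{sl}_3(\Z_p)
\]
has integral eigenvalues. For $p$ odd and $n\geq5$ we have $[p^n\lf,p^n\lf]\subseteq p^{n+1}\lf$, so $\exp(p^n\lf)$ is a group satisfying $(\mathrm E_n)$. If it were conjugate into $\mathrm{SL}_3(p^n)$, then $\lf$ would lie in a conjugate of the ring $\mathrm M_3(\Z_p)$. But $p^{-2}AB$ has the eigenvalue $p^{-2}$.
\end{example}

\subsection{Preliminary lemmas}

Put $\tau_j(Y)=\tr(\ad Y)^j$ and $\tau=(\tau_2,\dots,\tau_d)$. Thus $\tau_2$ is the Killing form. Let $\mathrm O$ be its orthogonal group, and regard the Lie bracket as a tensor $\beta$.

\begin{lemma}\label{lem:covariant}
There is a polynomial map $\Psi$ with rational coefficients such that $\Psi(g\tau)=g\beta\otimes g\beta$ for all $g\in\mathrm O$.
\end{lemma}

\begin{proof}
We work over $\mathbf{C}$. Let $\Sigma\leq\mathrm O$ be the stabilizer of $\tau$, and let $A\in\operatorname{Lie}\Sigma$. The vector field $Y\mapsto AY$ annihilates the $\tau_j$. On a Cartan subalgebra the $\tau_j$ have no common zero other than $0$, so every invariant polynomial is algebraic over them. Hence the vector field annihilates all invariant polynomials.

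By a theorem of Dixmier \cite{Dix}, a polynomial vector field with this property has the form $Y\mapsto[P(Y),Y]$ with $P$ polynomial. Comparing linear terms gives $A=\ad P(0)$. So $\operatorname{Lie}\Sigma=\ad\h$.

Each $s\in\Sigma$ therefore induces an automorphism $\theta$ of $\h$. By Schur's lemma $s\theta^{-1}$ is a scalar, and it is orthogonal, so $s=\pm\theta$. Thus $\Sigma$ fixes $\beta\otimes\beta$, and $g\tau\mapsto g\beta\otimes g\beta$ is a morphism on the orbit $\mathrm O\tau$, defined over $\Q$.

The identity component of $\Sigma$ acts irreducibly on $\h$, so it lies in no proper parabolic subgroup of $\mathrm{SO}$. By Kempf's criterion \cite[\S3]{Kem} the orbit is closed. The morphism therefore extends to a polynomial map on the ambient vector space.
\end{proof}

Choose $p_0>d$ so that, for $p>p_0$, the Killing form is perfect on $\h_0=\h_\Z\otimes\Z_p$ and the coefficients of $\Psi$ in a Chevalley basis are $p$--integral.

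\begin{lemma}\label{lem:lattice}
Let $p>p_0$, and let $\lf\subseteq\h\otimes\Q_p$ be a lattice such that $\ad Y$ has integral eigenvalues for all $Y\in\lf$. Then $\vol(\lf)\leq\vol(\h_0)$. If equality holds, $\lf$ is a Lie algebra over $\Z_p$ with perfect Killing form.
\end{lemma}

\begin{proof}
Each $\tau_j$ takes integral values on $\lf$. As $j<p$, polarization shows that it has integral coefficients in a basis of $\lf$. In particular the Killing form is integral on $\lf$. Its discriminant on $\h_0$ is a unit, so $\vol(\lf)\leq\vol(\h_0)$, with equality exactly when the form is perfect on $\lf$.

In that case $\lf\otimes\mathcal O$ and $\h_0\otimes\mathcal O$ both have orthonormal bases. So some $g\in\mathrm O(\Qb_p)$ maps the first onto the second. Then $g\tau$ has integral coefficients in the Chevalley basis. By Lemma \ref{lem:covariant} so does $g\beta\otimes g\beta$, and hence so does $g\beta$. This says that $\beta$ preserves $\lf\otimes\mathcal O$. Therefore $[\lf,\lf]\subseteq\lf$.
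\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}

The group $H$ lies in the product of its projections to the simple factors, so we may assume that $\mathcal G$ is simple. The center has order prime to $p$, so $H$ embeds in the adjoint group. By $(\mathrm E_n)$, the logarithm converges on $H$, and $H$ is torsion free.

A torsion free $p$--adic analytic pro--$p$ group of dimension less than $p$ is saturable \cite[Theorem A]{GK}. This means in particular that it is a $\Z_p$--lattice under the addition $\lim(x^{p^j}y^{p^j})^{p^{-j}}$, which the logarithm turns into ordinary addition. Hence $\log H=p^n\lf$ for a lattice $\lf$, and $\lf$ satisfies the hypothesis of Lemma \ref{lem:lattice}.

The Jacobian $\det\big((1-e^{-\ad Y})/\ad Y\big)$ of the exponential map is a unit on $p^n\lf$ and on $p^n\h_0$. So
\[
\mu(H)/\mu(\mathcal G(p^n))=\vol(\lf)/\vol(\h_0)\leq1 .
\]
Suppose that equality holds. A Lie algebra over $\Z_p$ with perfect Killing form is the Lie algebra of an adjoint semisimple $\Z_p$--model of its generic fibre \cite[Corollary 1.3]{Vas}. Thus $H=\exp(p^n\lf)$ is the congruence subgroup of level $p^n$ of a hyperspecial subgroup. Hyperspecial subgroups are conjugate under the adjoint group, which proves the theorem. \qed

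\section{Lattices with the same lengths}\label{sec:lengths}

\subsection{A counting lemma}

Call $x,y\in\R_{>0}^r$ \textbf{related} if $\prod x_i^{a_i}=\prod y_i^{b_i}$ for some $a,b\in\Z^r$ with $a\neq0$.

\begin{lemma}\label{lem:count}
Fix $D\geq1$ and $\varepsilon>0$. There are $O(B^\varepsilon)$ unrelated pairs $(x,y)$ with $q(\log x)=q(\log y)$ whose coordinates are algebraic of degree at most $D$ and height at most $B$.
\end{lemma}

\begin{proof}
The set $Z=\{(x,y):q(\log x)=q(\log y)\}$ is definable in the o--minimal structure $\R_{\exp}$ \cite{Wil}. We use Pila's version \cite[Theorem 1.6]{Pil} of the Pila--Wilkie theorem. It says that all but $O(B^\varepsilon)$ points of $Z$ of degree at most $D$ and height at most $B$ lie on a connected semialgebraic subset of $Z$ of positive dimension. It suffices to show that such a point $(x,y)$ is a related pair.

Choose a nonconstant continuous semialgebraic arc in $Z$, parametrized by $[0,1)$, starting at $(x,y)$ and analytic on $(0,1)$. Let $u(s)\in\R^{2r}$ be its coordinatewise logarithm. Let $e_1,\dots,e_l\in\Q^{2r}$ be a basis of the smallest rational subspace containing all $u(s)-u(0)$, and write
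\[
u(s)=u(0)+\sum f_j(s)e_j .
\]
We have $l\geq1$. By minimality, the $f_j$ are linearly independent over $\Q$ modulo constants. Ax's theorem \cite{Ax} says that the functions $f_j,e^{f_j}$ then generate a field of transcendence degree at least $l+1$ over $\mathbf{C}$. The $e^{f_j}$ are algebraic functions of $s$, so the $f_j$ are algebraically independent.

The quadratic form $q\oplus(-q)$ vanishes at $u(s)$, so it vanishes on the whole affine space $u(0)+\sum\R e_j$. Write $e_1=(e',e'')$, and let $\langle\,,\rangle$ be the bilinear form of $q$. We obtain $q(e')=q(e'')$ and $\langle\log x,e'\rangle=\langle\log y,e''\rangle$. The first equation gives $e'\neq0$, because $q$ is definite. After clearing denominators, the second says that $x$ and $y$ are related.
\end{proof}

\subsection{Matching elements}

Let $\gamma\in\G_1(\Q)$ be generic with torus $T$. In type $B_n$, let $t\in T(\Q)$ be the element on which the short roots equal $-1$ and the long roots equal $1$.

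\begin{definition}
An element $\delta\in\G_2(\Q)$ \textbf{matches} $\gamma$ if there is a $\Qb$--isomorphism $f\colon\G_1\to\G_2$ whose restriction to $T$ is defined over $\Q$, such that either $f(\gamma)=\delta$, or the type is $B_n$ and $f(\gamma t)=\delta$. In the second case the match is \textbf{twisted}.
\end{definition}

An element matching $\gamma$ is again generic. The next lemma sharpens the isogeny theorem of \cite[\S4]{PR} in the case of equal lengths.

\begin{lemma}\label{lem:match}
Let $\gamma\in\G_1(\Q)$ be generic and let $\delta\in\G_2(\Q)$ be semisimple. If $\ell(\gamma)=\ell(\delta)$, $E(\gamma)\subseteq E(\delta)$ and $\rank\G_2\leq\rank\G_1$, then $\delta$ matches $\gamma$.
\end{lemma}

\begin{proof}
Let $T'$ be a maximal $\Q$--torus containing $\delta$, with roots $\Phi'$ and Weyl group $W'$. Counting dimensions shows that the ranks are equal, that $E(\gamma)=E(\delta)$, and that evaluation at $\delta$ is injective. We get a Galois equivariant isomorphism
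\[
\psi\colon X(T)\otimes\Q\to X(T')\otimes\Q
\]
such that $\chi(\gamma)$ and $\psi(\chi)(\delta)$ agree in $\Qb^\times\otimes\Q$. The two groups have the same type and rank, so $\Phi$ and $\Phi'$ are isomorphic. Since $\Gal(\Qb/F)$ acts on $X(T')$ through $W'$, we have $\psi W\psi^{-1}\subseteq W'$. The orders agree, so this is an equality.

By irreducibility, $\psi$ is a similarity for the inner products given by the Killing forms. Its transpose takes the functional $\log|\cdot(\delta)|$ to $\log|\cdot(\gamma)|$. These have norms $\ell(\delta)$ and $\ell(\gamma)$, so $\psi$ is an isometry.

Conjugation by $\psi$ takes reflections to reflections. So for each $\alpha\in\Phi$ we have $\psi(\alpha)=c\alpha'$ with $\alpha'\in\Phi'$ and $c\in\Q$. Then $c^2$ is a ratio of squared root lengths, so it is one of $1,2^{\pm1},3^{\pm1}$. Thus $c=\pm1$ and $\psi(\Phi)=\Phi'$. As the groups are adjoint, $\psi$ defines a $\Q$--isomorphism $T\to T'$. By the isomorphism theorem it extends to a $\Qb$--isomorphism $f\colon\G_1\to\G_2$.

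Put $z=\gamma^{-1}f^{-1}(\delta)\in T(\Q)$. Each $\alpha(z)$ is a root of unity of degree at most $d_0^2$, so it lies in $F$. Since $\Gal(\Qb/F)$ acts through all of $W$, the point $z$ is fixed by $W$. Hence $\alpha(z)^{\langle\alpha_1,\alpha^\vee\rangle}=1$ for all roots $\alpha,\alpha_1$. Taking $\alpha_1=\alpha$ gives $\alpha(z)=\pm1$. Unless $\alpha$ is a short root in type $B_n$, there is $\alpha_1$ with $\langle\alpha_1,\alpha^\vee\rangle=-1$, and then $\alpha(z)=1$. In type $B_n$ the Galois group is transitive on the short roots, so $z$ is $1$ or $t$.
\end{proof}

\begin{proposition}\label{prop:match}
Let $\Gamma_1,\Gamma_2$ be lattices in $\Isom(X)$ with $\LS(\Gamma_1)=\LS(\Gamma_2)$, and let $\G_1,\G_2$ be their admissible groups. Every coset in $\Gamma_1^0$ contains a generic element $\gamma$ with the following property: for $i=1,2$, every $\delta\in\Gamma_i$ with $\ell(\delta)=\ell(\gamma)$ lies in $\Gamma_i^0$ and matches $\gamma$.
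\end{proposition}

\begin{proof}
By Lemma \ref{lem:generic}(2) we may assume that all $\R$--regular elements of the coset are generic. If two of them, $\gamma$ and $\gamma'$, have $x(\gamma)=x(\gamma')$, then they have the same length and $E(\gamma)\cap E(\gamma')\neq0$. By irreducibility and Lemma \ref{lem:match} they match. So $x(\gamma)$ determines $\tr\Ad\gamma$ up to two possibilities.

By Lemma \ref{lem:many}, for some arbitrarily large $R$, the generic elements of the coset with $\ell(\gamma)\leq R$ give at least $\frac12e^{cR}$ points $x(\gamma^m)$. Apply Lemma \ref{lem:count} with $B=e^{mR}$ and $\varepsilon<c/m$, using \eqref{eq:q} and \eqref{eq:height}. We find a generic $\gamma$ in the coset such that $x(\gamma^m)$ is related to $x(\delta^m)$ for \emph{every} $\delta\in\Gamma_1\cup\Gamma_2$ of length $\ell(\gamma)$.

For $a\neq0$, the number $\prod x_i(\gamma^m)^{2a_i}$ equals $(\chi+\bar\chi)(\gamma^m)$ for a character $\chi$ that is nontrivial on the maximal $\R$--split torus of $T$. Then $\chi+\bar\chi\neq0$, so this number is a nonzero element of $E(\gamma)$. The relation shows that $E(\gamma)\cap E(\delta^m)\neq0$, and therefore $E(\gamma)\subseteq E(\delta^m)$.

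There is such a $\delta$ in $\Gamma_2$, so $\rank\G_1\leq\rank\G_2$. By symmetry the ranks are equal. Lemma \ref{lem:match} now shows that $\delta^m$ matches $\gamma^m$ for every $\delta$ as above. In particular $\delta^m$ generates a Zariski dense subgroup of a maximal torus. As $\delta$ commutes with $\delta^m$, it fixes a Cartan subalgebra of $\g$ pointwise. Such an automorphism is inner over $\mathbf{C}$, so $\delta\in G(\R)$. Finally $E(\delta)=E(\delta^m)$, and Lemma \ref{lem:match} applies to $\gamma$ and $\delta$.
\end{proof}

\subsection{The algebraic group}

The cohomological argument below is of the kind used in \cite[\S6]{PR} and \cite{Gar}.

\begin{lemma}\label{lem:group}
In the setting of Proposition \ref{prop:match}, suppose that $\G_1$ satisfies \textup{(H1)}. Then $\G_1\cong\G_2$ over $\Q$.
\end{lemma}

\begin{proof}
Let $V$ be the finite set of primes at which one of the groups is not quasi-split. Apply Proposition \ref{prop:match} to the coset of Lemma \ref{lem:generic}(1). We obtain a torus $T$ that contains a maximal split torus of $\G_1$ over $\R$ and over $\Q_p$ for all $p\in V$. We also obtain $f\colon\G_1\to\G_2$ whose restriction to $T$ is defined over $\Q$. So the $\Q_p$--rank of $\G_2$ is at least that of $\G_1$ for $p\in V$. By symmetry these ranks are equal, and both real ranks are $r$.

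The automorphisms $c_\sigma=f^{-1}\circ\sigma(f)$ fix $T$ pointwise. They therefore form a cocycle $c$ with values in $T$, and $\G_2$ is the twist of $\G_1$ by $c$. By the Hasse principle for adjoint groups \cite[Theorem 6.22]{PlR}, it suffices to show that $c$ is trivial in $H^1(\Q_v,\G_1)$ at every place $v$.

If $v$ is a prime outside $V$, both groups are quasi-split. Then $c$ is cohomologous to a cocycle in a maximal torus of a Borel subgroup. That torus is induced, so the class is trivial.

Otherwise let $A\subseteq T$ be a maximal $\Q_v$--split torus. Let $J$ be its centralizer and $\bar J=J/Z(J)$. The ranks agree, so both $\bar J$ and its twist by $c$ are anisotropic. Over $\R$, the only class in a compact adjoint group with compact twist is the trivial class. Over $\Q_p$, (H1) says that $\bar J$ is a product of restrictions of scalars of groups $\mathrm{PGL}_1(D)$, with $D$ a quaternion division algebra. Any nontrivial class makes one of these factors isotropic.

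In both cases $c$ is trivial in $H^1(\Q_v,\bar J)$, so it comes from $H^1(\Q_v,Z(J))$. As $\G_1$ is adjoint, the simple roots outside $J$ form a Galois stable basis of the character group of $Z(J)$. So $Z(J)$ is an induced torus, and $H^1(\Q_v,Z(J))=0$.
\end{proof}

\section{Spectral preliminaries}\label{sec:spectral}

\begin{theorem}[{\cite{DG,DKV}, \cite[Theorem 10.1]{PR}}]\label{thm:DG}
Isospectral closed manifolds covered by $X$ have the same volume and the same set of lengths of closed geodesics.
\end{theorem}

We need one more invariant. Let $\Gamma\leq\Isom(X)$ be a torsion free cocompact lattice, and let $\gamma\in\Gamma^0$ be generic with torus $T$. The axes of $\gamma$ fill out a maximal flat $\mathcal F_\gamma$. The argument at the end of Proposition \ref{prop:match} shows that the centralizer $\Gamma_\gamma$ lies in $T(\Q)$. It is commensurable with $T(\Z)$ and acts cocompactly on $\mathcal F_\gamma$ by translations. Put
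\[
v_\Gamma(\gamma)=\vol(\Gamma_\gamma\backslash\mathcal F_\gamma),\qquad
D(\gamma)=\prod_{\alpha\in\Phi,\ |\alpha(\gamma)|>1}|\alpha(\gamma)|^{1/2}\,|1-\alpha(\gamma)^{-1}|.
\]
We call $\ell>0$ \textbf{regular for} $\Gamma$ if every element of $\Gamma$ of length $\ell$ is a generic element of $\Gamma^0$. In that case we define
\[
w_\Gamma(\ell)=\sum_{[\gamma]:\ \ell(\gamma)=\ell}v_\Gamma(\gamma)/D(\gamma),
\]
a finite sum over conjugacy classes of $\Gamma$.

\begin{lemma}\label{lem:weight}
Let $\ell$ be regular for $\Gamma$.
\begin{enumerate}
\item If $\Lambda\backslash X$ is isospectral to $\Gamma\backslash X$ and $\ell$ is regular for $\Lambda$, then $w_\Lambda(\ell)=w_\Gamma(\ell)$.
\item If $\Delta\leq\Gamma$ has index $j$, then $w_\Delta(\ell)\leq j\,w_\Gamma(\ell)$. Equality holds exactly when $\Delta$ contains every element of $\Gamma$ of length $\ell$.
\end{enumerate}
\end{lemma}

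\begin{proof}
(1) This is a case of the trace formula of \cite{DKV}; we recall the computation. Let $\rho$ be the half sum of the positive restricted roots. Let $k_s$ be the kernel on $X$ of $\cos(s\sqrt{\mathcal L-|\rho|^2})$, where $\mathcal L$ is the Laplacian. As a distribution in $s$, the trace of this operator on $\Gamma\backslash X$ depends only on the spectrum. It is the locally finite sum
\[
\sum_{[\gamma]}\int_{\Gamma_\gamma\backslash X}k_s(x,\gamma x)\,dx .
\]
The term of $\gamma$ is smooth away from $s=\pm\ell(\gamma)$ \cite{DG}.

Let $\gamma$ be generic, with hyperbolic part $\exp Y$, and let $U$ be the unipotent group that it expands. In Iwasawa coordinates, substitute $u\mapsto\gamma^{-1}u^{-1}\gamma u$ on $U$. The term of $\gamma$ becomes $v_\Gamma(\gamma)/D(\gamma)$ times the Abel transform of $k_s$ at $Y$. This transform is the Euclidean wave kernel of $\R^r$ at distance $|Y|=\ell$. It depends only on $s$ and $\ell$, and it is singular at $s=\ell$. So the singularity of the trace at $\ell$ determines $w_\Gamma(\ell)$.

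(2) Let $\mathcal F$ be the disjoint union of the flats $\mathcal F_\gamma$ over all $\gamma\in\Gamma$ of length $\ell$. Then $w_\Gamma(\ell)$ is the integral of $1/D$ over $\Gamma\backslash\mathcal F$. The space $\Delta\backslash\mathcal F$ covers $\Gamma\backslash\mathcal F$ with degree $j$, and $w_\Delta(\ell)$ is the integral over those of its components that have $\gamma\in\Delta$.
\end{proof}

\section{Proof of the main theorems}\label{sec:main}

Both theorems are deduced from one proposition. Its proof follows the plan of \cite[\S6]{KM}.

\begin{proposition}\label{prop:key}
Assume \textup{(H1)--(H3)}, and let $K$ be a level of type $(S,N)$. Let $P$ be the union of $S$ and the set of prime factors of $N$, and fix $p_1\in P$ with $p_1>p_0$. Let $\Lambda\leq\Isom(X)$ be a lattice with $\LS(\Lambda)=\LS(\Gamma_K)$. After conjugating $\Lambda$ by an isometry, the following hold.
\begin{enumerate}
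\item[(i)] $\Lambda^0$ is an arithmetic subgroup of $\G(\Q)$. Its elements that are topologically unipotent at $p_1$ form a subgroup $\Lambda^+$ of index at most $2$, and $\Lambda^+=\Lambda^0$ outside type $B_n$.
\item[(ii)] There are a compact open subgroup $U=\prod U_p$ of $\Gt(\Af)$ and a subgroup $\Lambda_1\leq\Gt(\Q)\cap U$ that $\pi$ maps isomorphically onto $\Lambda^+$. The group $U_p$ is pro--$p$ for $p\in P$, and it satisfies $(\mathrm E_n)$ if $p^n\mid N$ with $n\geq1$.
\item[(iii)] We have
\[
\frac{\vol(\Lambda^+\backslash X)}{\vol(X_K)}=[\Gt(\Q)\cap U:\Lambda_1]\prod_p\frac{\mu(K_p)}{\mu(U_p)},
\]
and every factor on the right is at least $1$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the algebraic group.} By Lemma \ref{lem:group}, the admissible group of $\Lambda$ is isomorphic to $\G$. The isomorphism induces an automorphism of $\g$, that is, an isometry of $X$. After conjugating by it, $\Lambda^0$ is arithmetic in $\G(\Q)$.

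Call $\lambda\in\Lambda^0$ \emph{matched} if it is generic and some element of $\Gamma_K$ matches it. By Proposition \ref{prop:match}, every coset in $\Lambda^0$ contains a matched element. Hence matched elements are dense in the closure of $\Lambda^0$ in $\G(\Q_p)$, for every $p$.

\emph{Step 2: the sign.} Let $H$ be the closure of $\Lambda^0$ in $\G(\Q_{p_1})$. Every element of $\Gamma_K$ is topologically unipotent at $p_1$. Outside type $B_n$, the same is then true of matched elements, and by density of all elements of $H$.

In type $B_n$, where $n\geq2$, the group $\G$ becomes a product of copies of $\mathrm{SO}_{2n+1}$ over $\Qb_{p_1}$. In each factor $t$ is conjugate to $\operatorname{diag}(1,-1,\dots,-1)$. By density, for each $h\in H$ the characteristic polynomials in the factors reduce either all to $(x-1)^{2n+1}$ or all to $(x-1)(x+1)^{2n}$. So every nontrivial element of $H$ of order prime to $p_1$ is an involution of the same shape as $t$.

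The product of two commuting involutions of this shape has the eigenvalue $-1$ with multiplicity $0$ or $2$ in each factor. As $2n>2$, the product is trivial. Thus a Sylow $2$--subgroup of $H$ has order at most $2$. It follows that $H$ has a subgroup of index at most $2$ containing no involution. This subgroup consists exactly of the topologically unipotent elements of $H$, which proves (i). Note that a match between an element of $\Lambda^0$ and an element of $\Gamma_K$ is untwisted exactly when the former lies in $\Lambda^+$.

\emph{Step 3: lifting.} The center of $\Gt$ has order prime to $p_1$. So the preimage in $\Gt(\Q_{p_1})$ of the closure of $\Lambda^+$ is the direct product of a central group of order prime to $p_1$ and a pro--$p_1$ group $\widetilde H$. Put
\[
\Lambda_1=\{\tilde\lambda\in\Gt(\Q)\cap\widetilde H:\pi(\tilde\lambda)\in\Lambda^+\}.
\]
Then $\pi$ maps $\Lambda_1$ injectively onto a subgroup of finite index in $\Lambda^+$.

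Let $\lambda\in\Lambda^+$ be matched, with $f(\lambda)=\pi(\tilde\gamma)$ and $\tilde\gamma\in\Gt(\Q)\cap K$. The lift $\tilde f$ of $f$ to $\Gt$ is defined over $\Q$ on the maximal torus lying over the torus of $\lambda$. So $\tilde\lambda=\tilde f^{-1}(\tilde\gamma)$ is a rational lift of $\lambda$. Like $\tilde\gamma$, it is topologically unipotent at every $p\in P$, and it has the same adjoint eigenvalues as $\tilde\gamma$. In particular $\tilde\lambda\in\Lambda_1$. Every coset of $\pi(\Lambda_1)$ in $\Lambda^+$ contains a matched element, so $\pi(\Lambda_1)=\Lambda^+$.

\emph{Step 4: the local groups.} Let $U_p$ be the closure of $\Lambda_1$ in $\Gt(\Q_p)$. Since $\Lambda_1$ is arithmetic, strong approximation shows that $U_p$ is compact and open, and that $U_p=K_p$ for almost all $p$. The lifts of matched elements are dense in $U_p$. Topological unipotence and the congruences in $(\mathrm E_n)$ are closed conditions. So Step 3 gives (ii).

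\emph{Step 5: volumes.} The formula in (iii) is \eqref{eq:vol}. It remains to see that $\mu(U_p)\leq\mu(K_p)$. For $p\in S$, the group $U_p$ is conjugate into $K_p$. For $p\mid N$ this is Theorem \ref{thm:local}. For the other primes it holds by the definition of a level.
\end{proof}

\subsection{Proof of Theorem \ref{thm:B}}

Here $\Lambda=\Lambda^0=\Lambda^+$, so the left side of (iii) equals $1$. Hence $\Lambda_1=\Gt(\Q)\cap U$ and $\mu(U_p)=\mu(K_p)$ for all $p$. By the case of equality in Theorem \ref{thm:local}, $U$ is a level of type $(\emptyset,N)$. Thus $\Lambda=\Gamma_U$. Every level of this type is the principal congruence subgroup of a level of type $(\emptyset,1)$, and levels conjugate under $\G(\Q)$ give isometric manifolds. This gives the bound $t(\G)$. \qed

\subsection{Proof of Theorem \ref{thm:A}}

Let $S_0$ consist of the set $S_1$ of Lemma \ref{lem:class}, all primes up to $2m|W|$, and two primes exceeding $p_0$. Then (H3) holds. Put $\Gamma=\Gamma_K$, and let $M=\Lambda\backslash X$ be a closed manifold isospectral to $X_K$. By Theorem \ref{thm:DG}, Proposition \ref{prop:key} applies, and $\vol(M)=\vol(X_K)$. So the left side of (iii) equals
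\[
j=[\Lambda:\Lambda^+]\leq2m .
\]

\emph{Step 1: $\Lambda^+$ is conjugate into $\Gamma$.} By (iii), $\mu(K_p)/\mu(U_p)\leq2m$ for all $p$. For $p\in S$, the group $U_p$ lies in a maximal pro--$p$ subgroup. For $p\mid N$, the ratio is a power of $p$, because both groups are pro--$p$. As $p>2m$ it equals $1$, and Theorem \ref{thm:local} shows that $U_p$ is conjugate to $K_p$. For the remaining primes $p>2m|W|$, so $U_p$ lies in a hyperspecial subgroup by Lemma \ref{lem:gap}.

Thus $U$ lies in a level of type $(S,N)$. By Lemma \ref{lem:class}, after conjugating $\Lambda$ by an element of $\G(\Q)$ we have $\Lambda^+\leq\Gamma$. Comparing volumes gives $[\Gamma:\Lambda^+]=j$. It remains to prove that $j=1$.

\emph{Step 2: choice of a length.} Suppose that $j>1$. Apply Proposition \ref{prop:match} to a nontrivial coset of $\Lambda^+$ in $\Gamma$. We obtain a generic $\gamma\in\Gamma\setminus\Lambda^+$ such that every element of $\Gamma\cup\Lambda$ of length $\ell=\ell(\gamma)$ matches $\gamma$. So $\ell$ is regular for both lattices, and
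\begin{equation}\label{eq:w}
w_\Lambda(\ell)=w_\Gamma(\ell)
\end{equation}
by Lemma \ref{lem:weight}(1). Since $p_1$ is odd, such a match is untwisted exactly when the element is topologically unipotent at $p_1$. So the matches in $\Gamma$ are untwisted, and a match in $\Lambda$ is untwisted exactly when the element lies in $\Lambda^+$.

\emph{Step 3: there are no twisted matches.} We may assume that the type is $B_n$. Let $\delta$ be an element of length $\ell$ in either lattice. The associated map $f$ is a $\Q$--isomorphism of tori that preserves roots. So it induces an isometry between the translation groups of $\mathcal F_\gamma$ and $\mathcal F_\delta$, and it takes $\Gamma_\gamma$ to a group commensurable with the centralizer of $\delta$. Hence the volume attached to $\delta$ is a positive rational multiple of $v_\Gamma(\gamma)$. Also $D(\delta)$ equals $D(\gamma)$ if the match is untwisted, and $D(\gamma t)$ if it is twisted.

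If a twisted match occurs, \eqref{eq:w} therefore shows that $D(\gamma)/D(\gamma t)$ is rational. Up to sign, this ratio is the nonzero real number
\[
\kappa=\prod_{\alpha\text{ short},\ |\alpha(\gamma)|>1}\frac{\alpha(\gamma)-1}{\alpha(\gamma)+1}.
\]
The short roots span, so some short root $\alpha_1$ occurs in the product. As $\gamma$ is generic, some $\sigma\in\Gal(\Qb/F)$ acts as the reflection in $\alpha_1$. It inverts $\alpha_1(\gamma)$ and fixes the other factors, since short roots that are not proportional are orthogonal. Thus $\sigma(\kappa)=-\kappa$, and $\kappa$ is irrational. So no twisted match occurs.

\emph{Step 4: equality.} Every element of $\Lambda$ of length $\ell$ now lies in $\Lambda^+$, whereas $\gamma\in\Gamma$ does not. Lemma \ref{lem:weight}(2) gives
\[
j\,w_\Lambda(\ell)=w_{\Lambda^+}(\ell)<j\,w_\Gamma(\ell),
\]
contradicting \eqref{eq:w}. Hence $j=1$ and $\Lambda=\Gamma$. \qed

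\section{Applications}\label{sec:app}

\subsection{Solitary towers}

\begin{proof}[Proof of Corollary \ref{cor:C}]
Suppose that $\G$ is anisotropic and satisfies (H1). Choose a prime $p\notin S_0$ with $p>p_0$ at which $\G$ splits. Fix a level of type $(S_0,1)$, and replace its component at $p$ by the congruence subgroups of level $p^n$. The resulting manifolds are solitary by Theorem \ref{thm:A}. Their fundamental groups form a decreasing sequence of normal subgroups with trivial intersection, so the injectivity radii tend to infinity.

Outside types $A_n$, $D_{2n+1}$ and $E_6$, the admissible group of any closed quotient of $X$ is anisotropic and satisfies (H1). Closed quotients exist by \cite{Bor}. This proves both assertions for these types.

For the three remaining types we construct one suitable $\G$. Write $G=\operatorname{Res}_{\mathbf K/\R}G_0$, with $\mathbf K=\R$ or $\mathbf{C}$ and $G_0$ absolutely simple. Choose a number field $k$ having an archimedean place $v_0$ with completion $\mathbf K$, such that the other archimedean places are real and there is at least one of them. Choose a quadratic extension $k'/k$ that is complex at those other places, and that splits at $v_0$ exactly when $G_0$ is of inner type. Let $w$ be a finite place of $k$ that is inert in $k'$.

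The compact forms of these types are outer. By \cite[Theorem 1]{PR06}, an inner form of the quasi-split adjoint group attached to $k'$ can be prescribed at all places other than $w$. So there is such a form $\mathbf H$ that is $G_0$ at $v_0$, compact at the other archimedean places, and quasi-split at all finite places other than $w$. At $w$ it is of outer type, so its anisotropic kernel has only factors of type $A_1$ \cite{T66}. The group $\G=\operatorname{Res}_{k/\Q}\mathbf H$ is anisotropic and satisfies (H1).
\end{proof}

\subsection{Principal congruence manifolds}

\begin{proof}[Proof of Corollary \ref{cor:D}]
Take $\G=\mathrm{PGSp}_{2g}$, so that $\Gt=\mathrm{Sp}_{2g}$ and $\Isom(X)=G(\R)$. This group is split of type $C_g$ with $g\geq3$, and (H1)--(H3) hold. Strong approximation and $\Af^\times=\Q^\times\widehat\Z^\times$ give $\G(\Af)=\G(\Q)\G(\widehat\Z)$. Hence $t(\G)=1$, and Theorem \ref{thm:B} applies.
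\end{proof}

\begin{corollary}
Let $\g$ be absolutely simple of type $G_2$, $F_4$ or $E_8$, and let $\G$ be admissible and anisotropic. If $N>1$ satisfies \textup{(H2)} with $S=\emptyset$, then $X_K$ is solitary for every level $K$ of type $(\emptyset,N)$.
\end{corollary}

\begin{proof}
Here $\Gt=\G$ and $\Isom(X)=G(\R)$. Groups of these types split over every $p$--adic field, so all levels of type $(\emptyset,1)$ are conjugate under $\G(\Af)$. Strong approximation gives $t(\G)=1$. Apply Theorems \ref{thm:DG} and \ref{thm:B}.
\end{proof}

\begin{remark}
We compare $X_K$ only with manifolds covered by $X$, and we do not show that the spectrum detects local symmetry. In types $A_n$, $D_{2n+1}$ and $E_6$, we answer the second question of the introduction only for the classes satisfying (H1). Some hypothesis is needed in Lemma \ref{lem:group} for these types, as the examples of \cite{LSV} show in type $A_n$.
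\end{remark}

\end{document}
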